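\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathscr D}
\newcommand{\scri}{\mathscr I}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfT}{\mathsf T}
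\newcommand{\sfZ}{\mathsf Z}
\newcommand{\bhm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CI}{\mathcal C^\infty}
\newcommand{\CIc}{\mathcal C^\infty_{\rm c}}
\newcommand{\CIdot}{\dot{\mathcal C}^\infty}
\newcommand{\Diffb}{\mathrm{Diff}_{\rm b}}
\newcommand{\bface}{\mathrm{bf}}
\newcommand{\tface}{\mathrm{tf}}
\newcommand{\zface}{\mathrm{zf}}
\newcommand{\slDelta}{\slashed{\Delta}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \textit{#1}}

\begin{document}

\title[Price's law to all orders]{Price's law to all orders and for all angular frequencies on Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50, Secondary 83C57, 35L05, 35C20}

\begin{abstract}
We determine the form of the complete late time expansion of scalar waves on subextremal Kerr spacetimes, uniformly from the event horizon to null infinity. At bounded radius, the terms are $t^{-3-n}(\log t)^k$ with $2k\leq n$, and for generic data every one of them occurs. For the radiation field they are $t^{-2-n}(\log t)^k$ with $k\leq n$. In both cases we compute the first term containing each power of $\log t$. The same restrictions on the logarithms hold on a general class of stationary asymptotically flat spacetimes.

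We also prove the decay rates conjectured by Zengino\u glu, Khanna, and Burko for every spherical harmonic mode excited on a Kerr spacetime by data of any given angular frequency. We find the leading terms explicitly and show that the rates are generically sharp at each radius $r\geq r_+$ and at null infinity.

The main step is to differentiate the low energy expansion of the resolvent with respect to the logarithm of the frequency, once in the near zone and once in the wave zone, and to compare the results.
\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

Let $g$ be the Kerr metric with mass $\bhm>0$ and specific angular momentum $a\in(-\bhm,\bhm)$. In Boyer--Lindquist coordinates, its wave operator is given by
\begin{equation}
\label{EqIBox}
  \varrho^2\Box_g=\Bigl(\frac{(r^2+a^2)^2}{\Delta}-a^2\sin^2\theta\Bigr)\pa_t^2+\frac{4\bhm a r}{\Delta}\pa_t\pa_\varphi+\frac{a^2}{\Delta}\pa_\varphi^2-\pa_r\Delta\pa_r+\slDelta,
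\end{equation}
where $\varrho^2=r^2+a^2\cos^2\theta$, $\Delta=r^2-2\bhm r+a^2$, and $\slDelta\geq0$ is the Laplacian on $\Sph^2$. The event horizon lies at the larger root $r_+$ of $\Delta$. Let $t_*$ be a time function whose level sets cross the future event horizon and future null infinity (see \S\ref{SsAM}). Then $g$ extends to $\R_{t_*}\times X^\circ$, $X^\circ=[\bhm,\infty)\times\Sph^2$, and we study the problem
\begin{equation}
\label{EqIIVP}
  \Box_g\phi=0,\qquad \phi|_{t_*=0},\ \pa_{t_*}\phi|_{t_*=0}\in\CIc(X^\circ).
\end{equation}
Set
\[
  \Phi_j:=\frac{t_*+r}{t_*^{j+2}(t_*+2r)^{j+2}},\qquad j\in\N_0.
\]
Hintz \cite[Theorem~1.2]{Hin22} proved that
\begin{equation}
\label{EqIHintz}
  |\phi-c\,\Phi_0|\leq C_\epsilon\,t_*^{-3+\epsilon}(t_*+r)^{-1},\qquad t_*\geq 1,
\end{equation}
where $c$ is an explicit nontrivial linear functional of the data. He conjectured that $c\,\Phi_0$ is the first term of a full expansion on a compactification $M_+$ of the spacetime, and asked whether rotation produces logarithmic terms that are absent for $a=0$; see \cite[Remark~1.8 and \S1.3]{Hin22}.

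The space $M_+$, recalled in \S\ref{SsAC}, has three faces at infinity. These are $\cK^+$ (where $t_*\to\infty$ with $r$ bounded), $I^+$ (where $t_*\to\infty$ with $t_*/r$ fixed), and null infinity $\scri^+$. A function has \emph{index set} $\cE$ at a face with defining function $x$ if it has an asymptotic expansion there in the terms $x^z(\log x)^k$, $(z,k)\in\cE$. We write
\[
  \cE_d(z):=\{(z+n,k)\colon n,k\in\N_0,\ d k\leq n\},\qquad d=1,2.
\]

\begin{thm}[Price's law to all orders]
\label{ThmI}
Let $\phi$ solve~\eqref{EqIIVP}, and let $c$ be the constant in~\eqref{EqIHintz}. Define positive rational numbers $\zeta_k$ by requiring that $\zeta(s)=\sum_{k\geq1}\zeta_ks^k$ solve $\zeta'=1+\frac{44}{3}\zeta+32\zeta^2$.
\begin{enumerate}
\item\label{ItIK} For $x$ in compact subsets of $X^\circ$,
\begin{equation}
\label{EqIK}
  \phi\sim\sum_{0\leq2k\leq n}\phi_{n,k}(x)\frac{(\log t_*)^k}{t_*^{3+n}},\qquad
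  \phi_{2k,k}=\tfrac12(k+1)(2k+2)!\,\zeta_{k+1}(-\bhm^2)^k c.
\end{equation}
If $c\neq0$, then none of the functions $\phi_{n,k}$ vanishes identically.
\item\label{ItIScri} The radiation field has the expansion
\begin{equation}
\label{EqIScri}
  \lim_{r\to\infty}r\phi\sim\sum_{0\leq k\leq n}\psi_{n,k}(\omega)\frac{(\log t_*)^k}{t_*^{2+n}},\qquad
  \psi_{k,k}=\tfrac14(k+1)(-2\bhm)^k c.
\end{equation}
\item\label{ItIGlobal} The function $\phi$ is polyhomogeneous on $M_+$, with index sets $\N\times\{0\}$ at $\scri^+$, $\cE_1(3)$ at $I^+$, and $\cE_2(3)$ at $\cK^+$. If $c\neq0$, none of these can be replaced by a smaller index set. In particular,
\begin{equation}
\label{EqIGlobal}
  |\phi-c\,\Phi_0|\leq C\,\frac{\log(2+\min(r,t_*))}{t_*^3(t_*+r)},\qquad t_*\geq1,
\end{equation}
and the logarithm cannot be omitted when $c\neq0$.
\end{enumerate}
All expansions and bounds are stable under $t_*\pa_{t_*}$, $r\pa_r$, and rotation vector fields.
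\end{thm}

At bounded radius, the error in Price's law is thus of size $t_*^{-4}$, with no logarithmic loss. The first logarithm is $-176\,\bhm^2c\,t_*^{-5}\log t_*$, and the first squared logarithm is $50240\,\bhm^4c\,t_*^{-7}(\log t_*)^2$. Neither the index sets nor the ratios $\phi_{2k,k}/c$ and $\psi_{k,k}/c$ depend on $a$, so rotation creates no new types of logarithmic terms.

The rate $t^{-3}$ was predicted by Price \cite{Pri72}, and was proved as an upper bound by Donninger--Schlag--Soffer \cite{DSS12} on Schwarzschild spacetimes and by Tataru \cite{Tat13} on a class which includes Kerr. The leading term was found by Angelopoulos--Aretakis--Gajic \cite{AAG18} in spherical symmetry, and on Kerr in \cite{Hin22} and \cite{AAG23a}. For leading terms for the Teukolsky equation see Ma--Zhang \cite{MZ23} and Millet \cite{Mil23}, and for dynamical backgrounds see Luk--Oh \cite{LO24}. The coefficient $\psi_{1,1}$ was computed in spherical symmetry in \cite{AAG19}, and its value on Kerr is recorded in \cite[Remark~1.1]{AAG23a}. In the physics literature, Casals--Ottewill \cite{CO15} and Casals--Kavanagh--Ottewill \cite{CKO16} calculated the first few orders of the branch cut contribution to individual modes of the Green function, and found the first logarithm two orders below the leading term, as in~\eqref{EqIK}. See \cite{CKNO26} for gravitational perturbations.

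The closest earlier work on expansions to all orders is by Sussman \cite{Sus24}. He refined the algorithm of \cite{Hin22} to prove polyhomogeneity of the low energy resolvent on asymptotically conic manifolds, and observed that this yields full expansions of waves. We therefore claim no novelty for the mechanism by which \emph{some} expansion exists, and in \S\ref{SE} we only supply a short proof in the form we need. What is new in Theorem~\ref{ThmI} is the determination of the optimal index sets and of the leading coefficient of every power of the logarithm. For full expansions on asymptotically Minkowski spacetimes, see Baskin--Vasy--Wunsch \cite{BVW18}.

\subsection{Sharp asymptotics for all angular frequencies}
\label{SsIM}

For $a=0$, a wave of angular frequency $\ell$ decays like $t^{-2\ell-3}$ \cite{Hin22,AAG23b}. For $a\neq0$, the term $a^2\sin^2\theta\,\pa_t^2$ in~\eqref{EqIBox} couples the spherical harmonics $Y_{\ell m}$, and the rates change. Below, $\varphi_*$ is an azimuthal angle which is regular at the horizon.

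\begin{thm}[The full Price law on Kerr spacetimes]
\label{ThmIM}
Let $0<|a|<\bhm$ and $\ell'\geq|m|$. Let $\Box_g\phi=0$, with Boyer--Lindquist data
\[
  (\phi,\pa_t\phi)|_{t=0}=(\phi_0(r),\phi_1(r))\,Y_{\ell'm}(\theta,\varphi),\qquad \phi_0,\phi_1\in\CIc((r_+,\infty)).
\]
Then $\phi=\sum_\ell\phi^\ell(t_*,r)Y_{\ell m}(\theta,\varphi_*)$, summed over $\ell\geq|m|$ with $\ell\equiv\ell'\bmod2$. For each such $\ell$ put
\[
  n_\cK=\begin{cases}\ell+\ell'+3,&\ell'\leq|m|+1,\\ \ell+\ell'+1,&\ell'\geq|m|+2,\end{cases}
  \qquad
  n_\scri=\begin{cases}\ell+2,&\ell\geq\ell',\\ \ell',&\ell\leq\ell'-2.\end{cases}
\]
Then, with the first estimate holding locally uniformly in $r\geq\bhm$,
\[
  \phi^\ell=C_\ell(r)t_*^{-n_\cK}+\cO(t_*^{-n_\cK-1}),\qquad
  \lim_{r\to\infty}r\phi^\ell=C_\ell^{\rm rad}t_*^{-n_\scri}+\cO(t_*^{-n_\scri-1}\log t_*).
\]
The amplitudes $C_\ell^{\rm rad}$ and $C_\ell(r)$, for each fixed $r\geq r_+$, are explicit and nontrivial linear functionals of $(\phi_0,\phi_1)$.
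\end{thm}

This follows from Theorem~\ref{ThmPF}, which allows sources that reach the horizon, bounds infinite sums of modes, and gives a single formula for the leading term in the whole forward cone.

Kerr tails were analyzed heuristically by Barack--Ori \cite{BO99} and Hod \cite{Hod00}, and the correct exponents were debated for a long time. Those in Theorem~\ref{ThmIM} were proposed for $m=0$ by Zengino\u glu--Khanna--Burko \cite{ZKB14} on numerical grounds; see also \cite{BK14}. The strongest earlier rigorous result known to us is \cite{AAG23a}, which gives the leading terms of the projections to $\ell=0$, $\ell=1$, and $\ell\geq2$ for generic data. The rates for general $\ell$ and $\ell'$ are stated in \cite[\S1.3]{AAG23a} as expected extensions, without proof.

\subsection{General stationary spacetimes and potentials}
\label{SsIG}

Separation of variables plays no role in the upper bounds on the index sets. They hold for all the metrics and potentials considered in \cite{Hin22}, which we call admissible (Definition~\ref{DefA}).

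\begin{thm}[Index sets on stationary asymptotically flat spacetimes]
\label{ThmIG}
Let $(g,V)$ be admissible. Let $\phi$ be the forward solution of $(\Box_g+V)\phi=f$, where $f$ is smooth, compactly supported in $t_*$, and rapidly decaying in $r$ with all derivatives. Then $\phi$ is polyhomogeneous on $M_+$ with index sets $\N\times\{0\}$ at $\scri^+$ and $\cE_1(3)$ at both $I^+$ and $\cK^+$. If $V=0$, then $\phi$ has index set $\cE_2(3)$ at $\cK^+$.
\end{thm}

Theorem~\ref{ThmI} shows that this is optimal for $V=0$. It is also optimal in the presence of potentials: for $V=\la x\ra^{-3}$ on Minkowski space, all the terms $t_*^{-3-k}(\log t_*)^k$ occur (Proposition~\ref{PropLV}). In particular, the $\epsilon$-loss in \cite[Theorem~1.9]{Hin22} can be reduced to one logarithm, but cannot be removed.

Throughout, we work with smooth data and do not count derivatives. Extremal black holes are not covered.

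\subsection{Method of proof}
\label{SsIP}

After a Fourier transform in $t_*$, late time behavior is governed by the frequency limit $\sigma\to0$. There are two regimes: the near zone, where $r$ is fixed, and the wave zone, where $y=\sigma r$ is fixed. Solving the two model problems alternately, as in \cite{Hin22,Sus24}, produces an expansion. Each step may add a logarithm, and most of these logarithms cancel.

Instead of following the cancellations, we differentiate the finished expansion with respect to $\log\sigma$. At fixed $r$, this gives a formal solution of the homogeneous equation which is regular in the interior. At fixed $y$, it gives one which is outgoing. These two kinds of solutions are transversal, so each derivative is as small as the difference of the two. That difference is the derivative with respect to $\log r$, which can be studied by a Frobenius argument in the overlap of the two zones. We show that it gains \emph{two} orders in a suitable filtration (Lemma~\ref{LemmaLKey}). This uses a parity property of the mass term and the divergence form of $\Box_g$.

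On Kerr, the leading logarithms then satisfy a Riccati equation. This step is a rigorous relative of the renormalization group resummation of tail logarithms in physics \cite{BFLS20,ILPZ25}. Theorem~\ref{ThmIM} is proved by expanding spheroidal harmonics into spherical ones, as in Hod's heuristic argument \cite{Hod00}. Since an expansion is already known to exist, its coefficients can be computed mode by mode, and no estimate uniform in $\ell$ is needed.

\subsection{Outline of the paper}

\begin{itemize}
\item In \S\ref{SA} we fix notation and state the resolvent estimates that we quote.
\item In \S\ref{SE} we show that the resolvent and the wave have full expansions.
\item In \S\ref{SL} we bound the powers of the logarithms and prove Theorem~\ref{ThmIG}.
\item In \S\ref{SK} we analyze single spheroidal modes on Kerr and prove Theorem~\ref{ThmI}.
\item In \S\ref{SPF} we treat mode coupling and prove Theorem~\ref{ThmIM}.
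\end{itemize}

\section{Asymptotically flat spacetimes}
\label{SA}

\subsection{Metrics and wave operators}
\label{SsAM}

Let $X$ be either the radial compactification of $\R^3$ or, in the Kerr case, its subset $[\bhm,\infty]_r\times\Sph^2_\omega$. Let $\rho$ be a defining function of the boundary at infinity which equals $|x|^{-1}$ for large $|x|$ (everywhere, in the Kerr case). Put $r=\rho^{-1}$ and $X^\circ=\{\rho>0\}$, and write $D=r\pa_r=-\rho\pa_\rho$ near infinity.

On Kerr we use the coordinates $t_*=t+h(r)$ and $\varphi_*=\varphi+\eta(r)$ of \cite[\S4.1]{Hin22}, up to a fixed rotation. They have the following properties. The function $h'-(r^2+a^2)/\Delta$ is smooth across $r_+$, the function $h+r+2\bhm\log r$ is smooth in $\rho$ near $\rho=0$, and $dt_*$ is timelike. Moreover, $\eta'=a/\Delta$ for $r\leq3\bhm$ and $\eta=0$ for large $r$.

We write $\Diffb^k(X)$ for the operators of order $k$ generated by smooth vector fields tangent to $\rho=0$. The space $\cA^\alpha(X)$ consists of the functions which are $\cO(\rho^\alpha)$ after applying any such operator. An order $\alpha-$ means $\alpha-\epsilon$ for every $\epsilon>0$, and $\CIdot(X)=\bigcap_\alpha\cA^\alpha(X)$. On Kerr, all these functions are smooth up to $r=\bhm$.

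\begin{definition}
\label{DefA}
A pair $(g,V)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $g$ is a subextremal Kerr metric or a stationary Lorentzian metric on $\R_{t_*}\times\R^3$. The covector $dt_*$ is timelike, and for large $r$ and some $\bhm\in\R$ we have
\begin{equation}
\label{EqAMetric}
  g^{-1}\equiv-2\pa_{t_*}\pa_r+(1-2\bhm\rho)\pa_r^2+r^{-2}g_{\Sph^2}^{-1}
\end{equation}
modulo a tensor whose components in the coordinates $(t_*,x)$ lie in $\rho^2\CI(X)$.
\item $V\in\rho^3\CI(X)$, and $\Box_g+V$ is spectrally admissible in the sense of \cite[Definition~2.9]{Hin22}. That is, it has no mode solution $e^{-i\sigma t_*}u$ with $0\neq u\in\cA^1(X)$ and $\operatorname{Im}\sigma\geq0$, and its resolvent obeys the polynomial high energy bounds stated there.
\end{enumerate}
\end{definition}

Subextremal Kerr metrics with $V=0$ are admissible by \cite[Lemmas~4.1 and 4.3]{Hin22}, which rest on the mode stability results of \cite{Whi89,SR15}.

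Let $\varrho^2\in\CI(X^\circ)$ be positive, with $|dg|=\varrho^2\,dt_*\,dr\,d\omega$ for large $r$. On Kerr we take the function in~\eqref{EqIBox}. By~\eqref{EqAMetric}, $\varrho^2\in r^2(1+\rho^2\CI(X))$. We work with $P:=\varrho^2(\Box_g+V)$. For large $r$ we have, as in \cite[Lemma~2.7]{Hin22},
\begin{equation}
\label{EqAP}
  P=L+2r\pa_{t_*}(D+1)+\rho E_2+\rho E_1\pa_{t_*}+E_0\pa_{t_*}^2,\qquad L:=-D^2-D+\slDelta,
\end{equation}
with $E_k\in\Diffb^k(X)$. Our Fourier transform is $\hat F(\sigma)=\int e^{i\sigma t_*}F\,dt_*$, with inverse $\cF^{-1}$, and $P(\sigma)$ is obtained from $P$ by replacing $\pa_{t_*}$ with $-i\sigma$. With $y=\sigma r$, so that $D=y\pa_y$, the first two terms of~\eqref{EqAP} become
\[
  P_\tface:=L-2iy(D+1).
\]

\subsection{Compactifications and function spaces}
\label{SsAC}

Let $X^\pm_{\rm res}$ be the blow-up of $\pm[0,1)_\sigma\times X$ at $\sigma=\rho=0$. Its faces $\bface,\tface,\zface$ have defining functions
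\[
  \rho_\bface=\frac{\rho}{\rho+|\sigma|},\qquad \rho_\tface=\rho+|\sigma|,\qquad \rho_\zface=\frac{|\sigma|}{\rho+|\sigma|}
\]
and radial vector fields $V_\bface=\rho\pa_\rho$, $V_\tface=\sigma\pa_\sigma+\rho\pa_\rho$, $V_\zface=\sigma\pa_\sigma$, where $\rho\pa_\rho$ is cut off to large $r$. We have $\zface\cong X$, and $(y,\omega)$ are coordinates on $\tface$. The space $\cA^{\alpha,\beta,\gamma}$ consists of the functions which are locally $\cO(\rho_\bface^\alpha\rho_\tface^\beta\rho_\zface^\gamma)$ after applying any power of $\sigma\pa_\sigma$ and any element of $\Diffb^k(X)$. Similarly, $\cA^{\alpha,\gamma}(\tface)$ denotes conormal functions of order $\alpha$ at $|y|=\infty$ and order $\gamma$ at $y=0$.

The region $t_*>1$ of $M_+$ is obtained from $X^+_{\rm res}$ by writing $t_*^{-1}$ in place of $\sigma$. The faces $\bface,\tface,\zface$ are then called $\scri^+,I^+,\cK^+$. This agrees with \cite[Definition~3.7]{Hin22}.

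All our index sets lie in $\Z\times\N_0$. They are closed under $(z,k)\mapsto(z+1,k)$ and under lowering $k$, and they have finitely many elements with $z<N$ for each $N$. A function $u\in\cA^{\alpha,\beta,\gamma}$ is \emph{polyhomogeneous at a face $H$} with index set $\cE$ if for every $N$,
\begin{equation}
\label{EqACrit}
  \prod_{(z,k)\in\cE,\ z<N}(V_H-z)\,u\quad\text{has order $N-$ at $H$ and the original orders elsewhere.}
\end{equation}
By integration along $V_H$, this is equivalent to an expansion in the terms $\rho_H^z(\log\rho_H)^k$ with conormal coefficients and remainders. We use the following standard fact \cite{Maz91,Mel96}. If $u$ is polyhomogeneous at two adjacent faces, then the coefficients of both expansions are polyhomogeneous at the corner, and they give the same double series, which is an asymptotic expansion of $u$ there. Since coefficients are unique, they can be computed in the interior of a face, one spherical harmonic at a time.

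\subsection{Spectral theory}
\label{SsAS}

Let $\sD=\CI((-1,1)_\sigma;\CIdot(X))$, and let $\chi\in\CIc((-\frac12,\frac12))$ equal $1$ near $0$. For $F\in\sD$ we put
\[
  u_F:=\chi(\sigma)P(\sigma)^{-1}F(\sigma),\qquad \phi_F:=\cF^{-1}u_F.
\]
The next theorem collects the resolvent estimates that we use.

\begin{thm}[Vasy \cite{Vas21a,Vas21b}, Hintz \cite{Hin22}]
\label{ThmA}
Let $(g,V)$ be admissible.
\begin{enumerate}
\item\label{ItALow} For $\sigma\in(-1,1)$ and $F\in\cA^{1-}(X)$, the equation $P(\sigma)u=F$ has a unique solution $u=P(\sigma)^{-1}F$ in $\cA^{1-}(X)$. If all $(\sigma\pa_\sigma)^kF(\sigma)$ are bounded in $\cA^{1-}(X)$ for $0<|\sigma|\leq\frac12$, then so are all $(\sigma\pa_\sigma)^kP(\sigma)^{-1}F(\sigma)$.
\item\label{ItAtf} For $F\in\cA^{1-,0-}(\tface)$, the equation $P_\tface u=F$ has a unique solution $u=P_\tface^{-1}F$ in $\cA^{1-,0-}(\tface)$.
\item\label{ItAHigh} For $F\in\CIc(\R_{t_*};\CIdot(X))$, the forward solution of $P\phi=F$, that is, the one vanishing for $t_*\ll0$, differs from $\phi_{\hat F}$ by a Schwartz function of $t_*$ with values in $\cA^{1-}(X)$.
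\end{enumerate}
\end{thm}

In \cite{Hin22}, part~\eqref{ItALow} is Theorem~2.11 together with the proof of Proposition~2.14, part~\eqref{ItAtf} is Theorem~2.22, and part~\eqref{ItAHigh} is Lemma~2.10 together with the beginning of the proof of Theorem~3.4. Potentials and Kerr metrics are treated in \S3.3 and \S4 there, and negative frequencies follow by complex conjugation. Note that our $P$ carries an extra factor $\varrho^2\sim r^2$.

Changing $\chi$ alters $\phi_F$ only by a Schwartz function of $t_*$ with values in $\cA^{1-}(X)$. We may therefore shrink the support of $\chi$ whenever convenient.

\section{Existence of full expansions}
\label{SE}

We fix an admissible pair $(g,V)$.

\subsection{Resolvent expansion}
\label{SsER}

The construction in this subsection follows \cite{Hin22,Sus24}. In particular, localizing the zero energy correction near $\zface$ is Sussman's modification of Hintz's algorithm.

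\begin{lemma}
\label{LemmaEModel}
If $F\in\cA^{1-}(X)$ is polyhomogeneous, then so is $P(0)^{-1}F$. If $F\in\cA^{1-,0-}(\tface)$ is polyhomogeneous at $y=0$, then so is $P_\tface^{-1}F$.
\end{lemma}

\begin{proof}
Let $P'$ be $P(0)$ or $P_\tface$, and $u=(P')^{-1}F$. In both cases $P'-L$ is a b-differential operator which vanishes at the boundary in question. Suppose $u$ is a finite polyhomogeneous sum plus a remainder of order $N-$. Then $Lu=F-(P'-L)u$ is such a sum plus a remainder of order $N+1-$. The Mellin transform turns $L$ into $\slDelta-z(z+1)$. The inverse of this family has poles only at integers, and it is bounded on each $H^s(\Sph^2)$ as $|\operatorname{Im}z|\to\infty$ in vertical strips. Localizing near the boundary and shifting the contour, we find that $u$ has an expansion with remainder of order $N+1-$. The claim follows by induction.
\end{proof}

Let $\cP^{\beta,\gamma}$ be the space of elements of $\cA^{1-,\beta-,\gamma-}(X^\pm_{\rm res})$ which are polyhomogeneous at $\tface$ and $\zface$.

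\begin{prop}
\label{PropERes}
For $F\in\sD$ and both signs of $\sigma$, we have $u_F\in\cP^{1,0}$.
\end{prop}

\begin{proof}
Let $\chi_0\in\CIc(\R)$ have small support and equal $1$ near $0$. Suppose first that $e\in\cP^{n+1,n}$. Its terms of order $n$ at $\zface$ are $\sigma^n(\log|\sigma|)^ke_k(x)$, with $e_k\in\cA^{1-}(X)$ polyhomogeneous. By Lemma~\ref{LemmaEModel},
\[
  u':=\chi_0(y)\sum_k\sigma^n(\log|\sigma|)^kP(0)^{-1}e_k\in\cP^{n+1,n}.
\]
For bounded $y$, the operator $P(\sigma)-P(0)$ is $y$ times a b-differential operator. Hence $e-P(\sigma)u'\in\cP^{n+1,n+1}$.

Suppose next that $e\in\cP^{n,n}$. Its terms of order $n$ at $\tface$ are $\sigma^n(\log|\sigma|)^ke_k(y,\omega)$, with $e_k\in\cA^{1-,0-}(\tface)$ polyhomogeneous at $y=0$. Then
\[
  u'':=\chi_0(\rho)\sum_k\sigma^n(\log|\sigma|)^kP_\tface^{-1}e_k\in\cP^{n,n}.
\]
By~\eqref{EqAP}, $P(\sigma)-P_\tface$ is $\rho_\tface$ times a b-differential operator. Hence $e-P(\sigma)u''\in\cP^{n+1,n}$.

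Starting from $F\in\cP^{1,0}$ and alternating these steps, we obtain for each $N$ a function $u_N\in\cP^{1,0}$ with $F-P(\sigma)u_N\in\cP^{N+1,N}$. Theorem~\ref{ThmA}\eqref{ItALow} applies to $\sigma^{1-N}$ times this error and gives $u_F-\chi u_N\in\cA^{1-,N-,N-1}$. Since $N$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Asymptotic behavior of waves}
\label{SsEW}

\begin{lemma}
\label{LemmaEFT}
Let $u\in\cA^{\alpha,\beta,\gamma}(X^\pm_{\rm res})$ be supported in $|\sigma|\leq\frac12$, with $\gamma>-1$ and $\beta-\alpha>-1$. Extend $u$ by zero. Then $\cF^{-1}u\in\cA^{\alpha,\beta+1,\gamma+1}(M_+)$, and the same holds with $t_*$ replaced by $-t_*$.
\end{lemma}

\begin{proof}
Put $w(\lambda)=\rho^\alpha\lambda^{\gamma+1}(\rho+\lambda)^{\beta-\alpha-\gamma}$. Integration by parts shows that the dyadic piece of $u$ on $|\sigma|\sim\lambda$ contributes $\cO(w(\lambda)\la\lambda t_*\ra^{-N})$ for every $N$. The quantity $\lambda\pa_\lambda\log w$ lies between the positive numbers $\gamma+1$ and $\beta-\alpha+1$. The sum over dyadic $\lambda$ is therefore $\cO(w(|t_*|^{-1}))$, which is the required weight. Derivatives satisfy the same bound because $t_*\pa_{t_*}\cF^{-1}=-\cF^{-1}(\sigma\pa_\sigma+1)$.
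\end{proof}

\begin{prop}
\label{PropEWave}
For $F\in\sD$, the function $\phi_F\in\cA^{1-,2-,1-}(M_+)$ is polyhomogeneous at $I^+$ and $\cK^+$. For $F\in\CIc(\R;\CIdot(X))$, the forward solution $\phi$ of $P\phi=F$ has the same expansions there as $\phi_{\hat F}$, and it is also polyhomogeneous at $\scri^+$, with index set $\N\times\{0\}$.
\end{prop}

\begin{proof}
We have $\cF^{-1}V_\zface=(V_{\cK^+}-1)\cF^{-1}$ and $\cF^{-1}V_\tface=(V_{I^+}-1)\cF^{-1}$. So the first claim follows by applying Lemma~\ref{LemmaEFT} to the functions~\eqref{EqACrit} formed from $u_F$. The second is Theorem~\ref{ThmA}\eqref{ItAHigh}.

For the third, put $\psi=r\phi$, and let $\pa_{t_*}^{-1}$ denote integration from $-\infty$. By~\eqref{EqAP}, for large $r$,
\begin{equation}
\label{EqEScri}
  2\pa_\rho\psi=E_2'\pa_{t_*}^{-1}\psi+E_1'\psi+E_0'\pa_{t_*}\psi-\pa_{t_*}^{-1}(rF),\qquad E_k'\in\Diffb^k(X).
\end{equation}
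Let $\cB^n$ consist of the functions which vanish for $t_*\ll0$ and are $\cO(\rho^{-\epsilon}\la t_*\ra^n)$ for all $\epsilon>0$, together with all derivatives along $\la t_*\ra\pa_{t_*}$, $\rho\pa_\rho$, and rotations. We know that $\psi\in\cB^0$, and $\pa_{t_*}^{-1}$ maps $\cB^n$ to $\cB^{n+1}$. Moreover, $\pa_\rho^nE_k'$ is a sum of b-differential operators composed with $\pa_\rho^i$, $i\leq n$. Differentiating~\eqref{EqEScri} thus gives $\pa_\rho^n\psi\in\cB^n$ by induction. Hence, with all b-derivatives,
\[
  \prod_{z=1}^n(\rho\pa_\rho-z)\,\phi=\rho^{n+1}\pa_\rho^n\psi=\cO\bigl(\rho^{1-\epsilon}(\rho t_*)^n\bigr),\qquad t_*\geq1.
\]
Near $\scri^+$, the function $\rho t_*$ defines $\scri^+$. So this is~\eqref{EqACrit} for $\phi$, regarded as an element of $\cA^{1-,1-,1-}$.
\end{proof}

We next relate the coefficients on the two sides. As in \cite[Remark~3.5]{Hin22}, causality ties together the two signs of $\sigma$. Recall that $\cF^{-1}(\sigma+i0)^z=e^{i\pi z/2}(t_*)_+^{-z-1}/\Gamma(-z)$. Differentiating $k$ times at $z=n\in\N_0$ shows that $\cF^{-1}(\sigma^n\log^k(\sigma+i0))$ vanishes for $t_*<0$. For $t_*>0$ it vanishes if $k=0$, and otherwise
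\begin{equation}
\label{EqELog}
  \cF^{-1}\bigl(\sigma^n\log^k(\sigma+i0)\bigr)=t_*^{-n-1}\Bigl((-1)^k(-i)^nk\,n!\,(\log t_*)^{k-1}+\text{lower powers of }\log t_*\Bigr).
\end{equation}

\begin{lemma}
\label{LemmaECoeff}
Let $F\in\sD$.
\begin{enumerate}
\item\label{ItECoeffK} The expansions of $u_F$ at $\zface$ for $\pm\sigma>0$ combine to $\sum\sigma^n\log^k(\sigma+i0)\,u_{n,k}(x)$. The expansion of $\phi_F$ at $\cK^+$ is its termwise inverse Fourier transform.
\item\label{ItECoeffI} Write the expansions of $u_F$ at $\tface$ as $\sum\rho^n(\log\rho)^ku^{n,k}(y,\omega)$, $y\in\R\setminus\{0\}$. Then each $\cF^{-1}_{y\to v}u^{n,k}$ vanishes for $v<0$, and in the interior of $I^+$ we have
\[
  \phi_F\sim\sum\rho^{n+1}(\log\rho)^k(\cF^{-1}u^{n,k})(v,\omega),\qquad v=\rho t_*.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $N$, choose $F'\in\CIc(\R;\CIdot(X))$ such that $F-\widehat{F'}$ vanishes to order $N$ at $\sigma=0$. Then $\phi_F-\phi_{\widehat{F'}}=\cO(|t_*|^{-N-1})$ by Theorem~\ref{ThmA}\eqref{ItALow} and Lemma~\ref{LemmaEFT}. By Theorem~\ref{ThmA}\eqref{ItAHigh}, it follows that $\phi_F$ decays rapidly as $t_*\to-\infty$, uniformly on $X$.

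Subtract from $u_F$ a truncation of either expansion, multiplied by $\chi$. By Lemma~\ref{LemmaEFT}, the remainder contributes at arbitrarily high order. The factor $\chi$ can then be dropped. Indeed, away from $\sigma=0$ each term is a symbol in $\sigma$, uniformly for bounded $x$ in case~\eqref{ItECoeffK} and for small $\rho$ in case~\eqref{ItECoeffI}, so the change is $\cO(|t_*|^{-\infty})$. Thus both expansions may be transformed termwise, as $t_*\to+\infty$ and as $t_*\to-\infty$. Together with the first paragraph, this proves~\eqref{ItECoeffI}.

For~\eqref{ItECoeffK}, define $u_{n,k}$ by the expansion for $\sigma>0$. The expansion for $\sigma<0$ differs from the claimed one by terms $d_{n,k}(x)\sigma^n(\log|\sigma|)^k1_{\sigma<0}$. For $t_*<0$, the inverse Fourier transform of $\sigma^n(\log|\sigma|)^k1_{\sigma<0}$ is $t_*^{-n-1}$ times a polynomial of exact degree $k$ in $\log|t_*|$. Rapid decay as $t_*\to-\infty$ forces all $d_{n,k}$ to vanish.
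\end{proof}

\section{Price's law to all orders}
\label{SL}

\subsection{Formal series at the corner}
\label{SsLC}

Fix a sign of $\sigma$. We study the double series of $u_F$ at $\tface\cap\zface$.

\begin{definition}
\label{DefLSeries}
A \emph{corner series} is a formal sum
\[
  A=\sum_{\beta,q\in\Z}\sigma^\beta y^qA_{\beta,q}=\sum_{\beta,q\in\Z}\sigma^{\beta+q}r^qA_{\beta,q},\qquad A_{\beta,q}\in\CI(\Sph^2)[\log r,\log|\sigma|],
\]
in which $\beta$ and $\beta+q$ are bounded below. Its \emph{rows} are $A_\beta=\sum_qy^qA_{\beta,q}$, and its \emph{order} is the least $\beta$ with $A_\beta\neq0$. A row is \emph{regular} if it contains no negative power of $y$. We set
\[
  \cW^\beta:=\{A\colon A\text{ has order}\geq\beta-1,\text{ and }A_{\beta-1}\text{ is regular}\}.
\]
\end{definition}

Corner series arise from two kinds of formal sums. A \emph{$\zface$-series} is a sum of terms $\sigma^\gamma(\log|\sigma|)^k$ times polyhomogeneous functions on $X$. A \emph{$\tface$-series} is a sum of terms $\sigma^\beta(\log|\sigma|)^k$ times functions on $\tface$ which are conormal at $|y|=\infty$ and polyhomogeneous at $y=0$. We only consider sums which give corner series when their coefficients are expanded, using $\log|y|=\log r+\log|\sigma|$. The operator $P(\sigma)$ acts on all three kinds of series. We call a $\zface$-series in its kernel an \emph{inner solution}, and a $\tface$-series in its kernel an \emph{outer solution}.

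Let $\mathsf j_\ell,\mathsf y_\ell$ be the spherical Bessel functions. Recall that
\[
  H_\ell(y):=e^{-iy}(\mathsf j_\ell+i\mathsf y_\ell)(y)=(-i)^{\ell+1}y^{-1}+\cdots
\]
is a polynomial in $y^{-1}$ of degree $\ell+1$ without constant term.

\begin{lemma}
\label{LemmaLTrans}
\leavevmode
\begin{enumerate}
\item\label{ItLInner} The coefficients of the lowest power of $\sigma$ in an inner solution lie in $\ker P(0)$. If its corner series has order $\geq\beta$, then only powers $\sigma^\gamma$ with $\gamma\geq\beta$ occur. In particular, row $\beta$ is regular.
\item\label{ItLOuter} The coefficients of the lowest power of $\sigma$ in an outer solution are finite linear combinations of the functions $H_\ell Y_{\ell m}$. In particular, this power is the order of its corner series, and the corresponding row is not regular.
\item\label{ItLTrans} If $A$ and $B$ are the corner series of an inner and an outer solution, and $A-B\in\cW^\beta$, then $B$ has order $\geq\beta$.
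\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of~\eqref{ItLInner} is the leading order of the equation. If the lowest power $\gamma$ were less than $\beta$, its coefficients would lie in $\cA^{1-}(X)$, on which $P(0)$ is injective.

In~\eqref{ItLOuter}, the coefficients lie in $\ker P_\tface$. In angular frequency $\ell$, this kernel is spanned by $H_\ell$ and $e^{-2iy}\overline{H_\ell}$, and conormality at $|y|=\infty$ excludes the second function. Only finitely many $\ell$ occur because the coefficients have finite order at $y=0$.

For~\eqref{ItLTrans}, suppose $B$ has order $\beta'\leq\beta-1$. Then $A$ has order $\geq\beta'$, so $A_{\beta'}$ is regular by~\eqref{ItLInner}. The row $(A-B)_{\beta'}$ is regular by assumption. So $B_{\beta'}$ is regular, which contradicts~\eqref{ItLOuter}.
\end{proof}

We treat $\log r$ and $\log|\sigma|$ as independent variables and define commuting operators on corner series by
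\[
  \sfZ:=\frac{\pa}{\pa\log|\sigma|},\qquad \sfN:=\frac{\pa}{\pa\log r}+2i\bhm\sigma,\qquad \sfT:=\sfZ-\sfN.
\]
These derivatives do not act on powers of $\sigma$ or $r$. Since the coefficients of $P(\sigma)$ contain no logarithms, all three operators commute with $P(\sigma)$. The operator $\sfZ$ differentiates in $\log|\sigma|$ at fixed $r$, so it also acts on $\zface$-series. The operator $\sfT+2i\bhm\sigma$ differentiates in $\log|\sigma|$ at fixed $y$, so $\sfT$ also acts on $\tface$-series.

The term $2i\bhm\sigma$ accounts for the logarithm in the tortoise coordinate. Set
\[
  \tilde A:=e^{iy}r^{2i\bhm\sigma}A,
\]
where both exponentials are expanded into their Taylor series. The map $A\mapsto\tilde A$ is a bijection which preserves orders and the spaces $\cW^\beta$. It turns $\sfN$ into $\pa/\pa\log r$ and commutes with $\sfZ$. It also turns $P(\sigma)$ into the spectral family $\tilde P(\sigma)$ of $P$ with respect to the time function $\tilde t=t_*+r+2\bhm\log r$.

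Let $V=0$. In the coordinates $(\tilde t,x)$ we have $P=-r^2\pa_\mu\mathfrak g^{\mu\nu}\pa_\nu$, where $\mathfrak g=|g|^{1/2}g^{-1}$, and~\eqref{EqAMetric} gives
\[
  \mathfrak g=-\pa_{\tilde t}^2+\sum_{k=1}^3\pa_{x^k}^2-2\bhm\rho(\pa_{\tilde t}^2+\pa_r^2)+\rho^2\mathfrak h(\omega)+\cO(\rho^3).
\]
Substituting $\rho=\sigma/y$, we obtain $\tilde P(\sigma)=Q_0+\sigma Q_1+\sigma^2Q_2+\cdots$ with
\begin{equation}
\label{EqLQ}
  Q_0=L-y^2,\qquad Q_1=2\bhm y^{-1}(D^2-y^2),\qquad Q_2=-y^2\delta_\mu\,y^{-2}\mathfrak h^{\mu\nu}\delta_\nu.
\end{equation}
Here $\delta_0=-i$, and $\delta_1,\delta_2,\delta_3$ are the Cartesian derivatives in the variable $y\omega$. A potential $V\in\rho^3\CI(X)$ changes $Q_1,Q_2,\ldots$, but not $Q_0$.

\subsection{Logarithms in the resolvent expansion}
\label{SsLR}

We first solve the equation $Q_0B=G$ for rows of angular frequency $\ell$, treating $\log|\sigma|$ as a constant. In this frequency,
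\begin{equation}
\label{EqLRec}
  Q_0y^q=-(q-\ell)(q+\ell+1)y^q-y^{q+2}.
\end{equation}
Call $y^q$ \emph{even} if $q\equiv\ell\bmod2$, and \emph{odd} otherwise. The indicial root $\ell$ is even and the root $-\ell-1$ is odd. So there are two Laurent series solutions of $Q_0B=0$,
\[
  J_\ell=(2\ell+1)!!\,\mathsf j_\ell=y^\ell+\cdots\ \ \text{(even)},\qquad
  K_\ell=-\frac{\mathsf y_\ell}{(2\ell-1)!!}=y^{-\ell-1}+\cdots\ \ \text{(odd)}.
\]
We shall use the following three facts.
\begin{enumerate}
\item[(a)] Every solution of $Q_0B=0$ is a linear combination of $J_\ell$ and $K_\ell$.
\item[(b)] If $G$ is an odd Laurent series with exponents $\geq q_0>-\ell-1$, then $Q_0B=G$ has a solution of the same kind.
\item[(c)] If $G$ is an even Laurent series, then $Q_0B=G$ has a solution which is a Laurent series plus a multiple of $J_\ell\log r$.
\end{enumerate}
For (a), subtract a combination of $J_\ell$ and $K_\ell$ so that the coefficients of $y^\ell$ and $y^{-\ell-1}$ vanish at $\log r=0$. The lowest term of what remains is annihilated by $(D-\ell)(D+\ell+1)$, and is therefore zero. Facts (b) and (c) follow by solving recursively with~\eqref{EqLRec}. In (c), the exponent $\ell$ is handled by
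\begin{equation}
\label{EqLJlog}
  Q_0(J_\ell\log r)=-(2D+1)J_\ell=-(2\ell+1)y^\ell+\cdots.
\end{equation}

\begin{lemma}
\label{LemmaLKey}
Let $A$ be a corner series with $P(\sigma)A=0$.
\begin{enumerate}
\item\label{ItLKey1} If $A$ has order $\geq\beta$, then $\sfN A$ has order $\geq\beta+1$.
\item\label{ItLKey2} If $V=0$ and $A\in\cW^\beta$, then $\sfN A\in\cW^{\beta+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leading row of $\tilde A$ lies in $\ker Q_0$, so by (a) it does not involve $\log r$. This proves~\eqref{ItLKey1}.

For~\eqref{ItLKey2}, write $\tilde A=\sigma^{\beta-1}(B_0+\sigma B_1+\sigma^2B_2+\cdots)$ with $B_0$ regular. We must show that $B_0$ and $B_1$ do not involve $\log r$, and that $\pa B_2/\pa\log r$ is regular. The equations are
\[
  Q_0B_0=0,\qquad Q_0B_1=-Q_1B_0,\qquad Q_0B_2=-Q_1B_1-Q_2B_0.
\]
The operator $Q_1$ preserves angular frequencies and exchanges even and odd series. It maps regular Laurent series to regular ones, since $D^2$ annihilates the term $y^0$.

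By (a), the frequency $\ell$ part of $B_0$ is a multiple of $J_\ell$. Thus $Q_1B_0$ is odd and regular in each frequency. By (a) and (b), the frequency $\ell$ part of $B_1$ is a regular Laurent series plus a multiple of $K_\ell$. In particular, it does not involve $\log r$. Since $Q_1K_\ell$ is even, the odd part of $Q_1B_1$ is regular.

Next, the form of $B_0$ shows that it is an affine function of $y\omega\in\R^3$ up to $\cO(y^2)$. Hence $\delta_\nu B_0=\xi_\nu+\cO(y)$ with $\xi_\nu$ independent of $y$ and $\omega$, and
\[
  Q_2B_0=-y^2\sum_{k=1}^3\delta_k\bigl(y^{-2}\mathfrak h^{k\nu}\xi_\nu\bigr)+\text{regular}=y^{-1}Y(\omega)+\text{regular}.
\]
A vector field on $\R^3\setminus\{0\}$ which is homogeneous of degree $-2$ has the same flux through all spheres about $0$. So $Y$ has mean zero.

It follows that in each frequency $\ell$, the right hand side of the equation for $B_2$ is a Laurent series whose odd part has exponents $>-\ell-1$. Indeed, they are $\geq0$ for $\ell=0$ and $\geq-1$ for $\ell\geq1$. By (a)--(c), the frequency $\ell$ part of $\pa B_2/\pa\log r$ is a multiple of $J_\ell$, which is regular.
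\end{proof}

Put $d=2$ if $V=0$, and $d=1$ otherwise.

\begin{prop}
\label{PropLRes}
Let $F\in\sD$, and let $U$ be the corner series of $u_F$. Suppose $U$ has order $\geq\beta$; this always holds for $\beta=1$. Then for $0\leq n\leq k$:
\begin{enumerate}
\item $\sfT^kU$ has order $\geq\beta+dk$;
\item $\sfZ^n\sfT^{k-n}U$ has order $\geq\beta+k$, and it lies in $\cW^{\beta+2k}$ if $V=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The source $F$ vanishes to infinite order at $\tface$, so $\sfT^kU$ comes from an outer solution for all $k\geq0$. The expansion of $F$ at $\zface$ has no logarithms, so $\sfZ^kU$ comes from an inner solution for $k\geq1$. All the series $\sfZ^n\sfT^{k-n}U$ lie in the kernel of $P(\sigma)$.

We use induction on $k$, the case $k=0$ being the hypothesis. Since $\sfZ-\sfT=\sfN$,
\begin{equation}
\label{EqLTelescope}
  \sfZ^n\sfT^{k-n}U-\sfT^kU=\sum_{n'<n}\sfN\bigl(\sfZ^{n'}\sfT^{k-1-n'}U\bigr).
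\end{equation}
By the inductive hypothesis and Lemma~\ref{LemmaLKey}, the right hand side has order $\geq\beta+k$, and it lies in $\cW^{\beta+2k}$ if $V=0$. In either case it lies in $\cW^{\beta+dk}$. For $n=k$, the left hand side is an inner solution minus an outer one, so Lemma~\ref{LemmaLTrans}\eqref{ItLTrans} gives the first claim. Inserting this into~\eqref{EqLTelescope} gives the second.
\end{proof}

\subsection{Logarithms in the expansion of waves}
\label{SsLW}

\begin{cor}
\label{CorLI}
Let $F\in\sD$, and suppose $U$ has order $\geq\beta$ for both signs of $\sigma$. Then $\phi_F$ has index set $\cE_1(\beta+2)$ at $I^+$. If $V=0$, and $\phi_{\rm lead}$ is the term of order $\beta+2$, homogeneous in $(t_*,r)$, then the term with index $(\beta+2+k,k)$ is
\begin{equation}
\label{EqLITop}
  \frac{(2\bhm\log r)^k}{k!}\,\pa_{t_*}^k\phi_{\rm lead}.
\end{equation}
\end{cor}

\begin{proof}
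Let $B$ be $\sfT^k$ applied to the $\tface$-series of $u_F$, and let $n=\beta+dk$. By Proposition~\ref{PropLRes} and Lemma~\ref{LemmaLTrans}\eqref{ItLOuter}, $B$ has no terms of order less than $n$, and $(\sfT+2i\bhm\sigma)B$ has none of order less than $n+1$. So the coefficient of $\sigma^n$ in $B$ is free of $\log|\sigma|$, and it is a polynomial in $y^{-1}$. Its degree is at most $n$, since $u_F$ has no negative powers of $\sigma$ at $\zface$. The term of order $n$ in $B$ is thus $\rho^n$ times a function which is polynomial in $y$ on each half line.

On $v\neq0$, the inverse Fourier transform of such a function is a single polynomial in $v^{-1}$. Our function is a linear combination of the $u^{n',k'}$ times nonnegative powers of $y$. So by Lemma~\ref{LemmaECoeff}\eqref{ItECoeffI} this polynomial vanishes for $v<0$, and hence identically.

Let $\sfN_I$ denote differentiation in $\log\rho$ at fixed $v$, acting on the expansion of $\phi_F$ at $I^+$. The inverse Fourier transform turns $\sfT$ into $\sfN_I+2\bhm\pa_{t_*}$. We have thus shown that $(\sfN_I+2\bhm\pa_{t_*})^k\phi_F$ has order $\geq\beta+2+dk$. The operator $\pa_{t_*}=\rho\pa_v$ raises orders by one and commutes with $\sfN_I$. In
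\[
  \sfN_I^k\phi_F=\sum_{k'=0}^k\binom k{k'}(-2\bhm\pa_{t_*})^{k-k'}(\sfN_I+2\bhm\pa_{t_*})^{k'}\phi_F,
\]
every summand therefore has order $\geq\beta+2+k$. If $d=2$, only the summand $k'=0$ contributes at that order. This gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmIG}]
Let $F$ be the Fourier transform of $\varrho^2f$. Polyhomogeneity and the index set at $\scri^+$ are given by Proposition~\ref{PropEWave}. The index set at $I^+$ is given by Corollary~\ref{CorLI} with $\beta=1$.

Let $k\geq1$. By Proposition~\ref{PropLRes}, $\sfZ^kU$ has order $\geq k+1$, and order $\geq2k$ if $V=0$. By Lemma~\ref{LemmaLTrans}\eqref{ItLInner}, the coefficient $u_{n,k}$ of Lemma~\ref{LemmaECoeff}\eqref{ItECoeffK} vanishes unless $n\geq k+1$, respectively $n\geq2k$. By~\eqref{EqELog}, it contributes terms with index $(n+1,k')$, $k'\leq k-1$. These lie in $\cE_1(3)$, respectively $\cE_2(3)$.
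\end{proof}

\subsection{Wave equations with stationary potentials}
\label{SsLV}

The next result shows that the distinction between $V=0$ and $V\neq0$ is necessary. It applies to $V=\la x\ra^{-3}$, and its hypothesis on $\phi$ holds for generic radial sources; see \cite[\S3.3]{Hin22} for both points.

\begin{prop}
\label{PropLV}
In Theorem~\ref{ThmIG}, let $g$ be the Minkowski metric with $t_*=t-\la x\ra$. Let $f$ and $V=V_0\rho^3+\cO(\rho^4)$ be radial, with $V_0\neq0$. If the coefficient of $t_*^{-3}$ at $\cK^+$ is nonzero, then so is the coefficient of $t_*^{-3-k}(\log t_*)^k$ for every $k$.
\end{prop}

\begin{proof}
Take $\sigma>0$. By Proposition~\ref{PropLRes}, terms of $\tilde U$ of total logarithmic degree $k$ lie in rows $\geq k+1$. So $\sigma^{-1}\tilde U$ is a formal power series in $\sigma$, $\xi=\sigma\log r$, and $\tau=\sigma\log\sigma$, whose coefficients are Laurent series in $y$. In these variables $D=y\pa_y+\sigma\pa_\xi$, and here $Q_1=V_0y^{-1}$.

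Write $\sigma^{-1}\tilde U=W_0+\sigma W_1+\cdots$. The equation $\tilde P(\sigma)\tilde U=0$ gives
\[
  W_0=c_1(\xi,\tau)\frac{\sin y}{y}+c_2(\xi,\tau)\frac{\cos y}{y},\qquad
  -(\pa_yy^2\pa_y+y^2)W_1=(2y\pa_y+1)\pa_\xi W_0-V_0y^{-1}W_0.
\]
Multiply the second equation by $y^{-1}\cos y$ or by $y^{-1}\sin y$. The left hand side becomes a $y$-derivative, so taking residues yields $\pa_\xi(c_1,c_2)=-V_0(c_2,c_1)$.

For $k\geq1$, row $k+1$ of $\sfZ^kU$ is regular, so $c_2(0,\tau)$ is a constant $\Lambda$. For $k\geq0$, row $k+1$ of $\sfT^kU$ is a multiple of $H_0$, so $c_1=ic_2$ at $\xi=-\tau$. Solving the system, we get
\[
  c_1(0,\tau)=i\Lambda\tan\bigl(\tfrac\pi4+iV_0\tau\bigr).
\]
For $k\geq1$, the coefficient of $\tau^k$ is the limit at infinity of $u_{k+1,k}\in\ker P(0)$, and $u_{k+1,k}$ vanishes exactly when this limit does. The hypothesis thus gives $\Lambda\neq0$. All Taylor coefficients of $\tan(\frac\pi4+s)$ are positive, so the claim follows from~\eqref{EqELog}.
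\end{proof}

\section{Asymptotics on subextremal Kerr spacetimes}
\label{SK}

From now on, $g$ is a subextremal Kerr metric and $V=0$.

\subsection{Separation of variables}
\label{SsKS}

Fix $m\in\Z$, write $Y_\ell=Y_{\ell m}(\theta,\varphi_*)$ for $\ell\geq|m|$, and let $\la-,-\ra$ be the inner product of $L^2(\Sph^2)$. With the usual normalization,
\begin{equation}
\label{EqKCos}
  \cos\theta\,Y_\ell=e_{\ell+1}Y_{\ell+1}+e_\ell Y_{\ell-1},\qquad e_\ell=\Bigl(\frac{\ell^2-m^2}{4\ell^2-1}\Bigr)^{1/2}.
\end{equation}
By~\eqref{EqIBox}, on functions with azimuthal number $m$ the operator $P(\sigma)$ is the sum of an ordinary differential operator in $r$ and the spheroidal Laplacian $\slDelta+a^2\sigma^2\sin^2\theta$. For $j\geq|m|$ and small real $\sigma$, the latter has a simple eigenvalue $\lambda_j(\sigma)=j(j+1)+\cO(\sigma^2)$ with normalized eigenfunction
\[
  S_j(\sigma)=\sum_\ell s_{j\ell}(\sigma)Y_\ell,\qquad S_j(0)=Y_j,\quad s_{j\ell}(\sigma)\in\R.
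\]
Both are analytic in $\sigma^2$, by perturbation theory. The orthogonal projection onto $S_j(\sigma)$ commutes with $P(\sigma)$, and hence with $P(\sigma)^{-1}$.

\begin{lemma}
\label{LemmaKSph}
\leavevmode
\begin{enumerate}
\item\label{ItKSph1} The coefficient of $\sigma^{2n}$ in $S_j$ involves only those $Y_\ell$ with $|\ell-j|\leq2n$ and $\ell\equiv j\bmod2$. For $\ell\geq j$ of the same parity as $j$,
\begin{equation}
\label{EqKb}
  s_{j\ell}=b_{j\ell}(a\sigma)^{\ell-j}+\cO(\sigma^{\ell-j+2}),\qquad
  b_{j\ell}:=\prod_{n=j+2,j+4,\ldots,\ell}\frac{e_ne_{n-1}}{(n-j)(n+j+1)}>0.
\end{equation}
\item\label{ItKSph2} For $N\geq\ell$, the analytic function $Y_\ell-\sum_{j\leq N}s_{j\ell}S_j$ of $\sigma$ vanishes to order $N-\ell+1$ at $\sigma=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalue equation reads $(\ell(\ell+1)-\lambda_j)s_{j\ell}=-a^2\sigma^2\la\sin^2\theta\,S_j,Y_\ell\ra$. By~\eqref{EqKCos}, multiplication by $\sin^2\theta$ changes the frequency by $0$ or $\pm2$, and $\la\sin^2\theta\,Y_{\ell-2},Y_\ell\ra=-e_\ell e_{\ell-1}$. Part~\eqref{ItKSph1} follows by induction.

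The sum in~\eqref{ItKSph2} equals $\frac1{2\pi i}\oint(z-\slDelta-a^2\sigma^2\sin^2\theta)^{-1}Y_\ell\,dz$, where the contour encloses the eigenvalues with $j\leq N$. In the Neumann series, the coefficient of $\sigma^{2n}$ is rational in $z$ and is $\cO(|z|^{-n-1})$ at infinity. If $\ell+2n\leq N$, all its poles lie inside the contour. For such $n\geq1$, its integral therefore vanishes.
\end{proof}

Next we describe the stationary solutions. Let $p_j$ be the monic polynomial of degree $j$ with
\begin{equation}
\label{EqKp}
  (\Delta p_j')'+2iam\,p_j'=j(j+1)p_j.
\end{equation}
It exists because the operator on the left is triangular on polynomials, with distinct diagonal entries $n(n+1)$. Let $\eta_0(r)=-\int_r^\infty a\Delta^{-1}dr$ for $r>r_+$. The difference $\eta_0-\eta$ is constant for $r\leq3\bhm$, and we extend it as a constant to $r\geq\bhm$. Define
\begin{equation}
\label{EqKR}
  R_j:=e^{im(\eta_0-\eta)}p_j=r^j+\cO(r^{j-1}),\qquad
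  \Lambda_j(G):=\int_{r_+}^\infty e^{2im\eta}R_j(r)\,G(0,r)\,dr.
\end{equation}
Here and below, $G=G(\sigma,r)$ is an element of $\sD$ which does not depend on the angles.

\begin{lemma}
\label{LemmaKStatic}
\leavevmode
\begin{enumerate}
\item\label{ItKStatic1} $R_j(r)\neq0$ for all $r\geq r_+$.
\item\label{ItKStatic2} The smooth solutions $w(r)$ of $P(0)(wY_j)=0$ are the multiples of $R_j$.
\item\label{ItKStatic3} If $P(0)(wY_j)=G(0)Y_j$ and $w\in Cr^{-j-1}+\cA^{j+2-}(X)$, then $C=\Lambda_j(G)/(2j+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p_j$ vanished to order $n\geq1$ at $r_+$, the lowest order term of~\eqref{EqKp} would give $n(n\Delta'(r_+)+2iam)=0$, which is impossible. If $am\neq0$, then $\Delta\operatorname{Im}(\bar p_jp_j')+am|p_j|^2$ is constant by~\eqref{EqKp} and nonzero at $r_+$, so $p_j$ has no real zeros. If $am=0$, then $p_j$ is a multiple of a Legendre polynomial in $(r-\bhm)/(r_+-\bhm)$. This proves~\eqref{ItKStatic1}.

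In terms of the angle $\varphi+\eta_0$, we have $P(0)=-\pa_r\Delta\pa_r-2a\pa_r\pa_\varphi+\slDelta$. So $R_jY_j\in\ker P(0)$. If $P(0)(wY_j)=G(0)Y_j$, then~\eqref{EqIBox} gives
\[
  -\pa_r\bigl(\Delta e^{2im\eta}(R_jw'-R_j'w)\bigr)=e^{2im\eta}R_jG(0),\qquad r\neq r_+,
\]
where for $r<r_+$ we let $\eta$ be any primitive of $a/\Delta$. The expression being differentiated tends to $0$ at $r_+$. For $G=0$, the Wronskian of $R_j$ and $w$ thus vanishes, and~\eqref{ItKStatic2} follows since $R_j(r_+)\neq0$. Integration over $(r_+,\infty)$ gives~\eqref{ItKStatic3}.
\end{proof}

\subsection{A single spheroidal mode}
\label{SsKM}

Put
\[
  \kappa_j:=(-1)^{j+1}\frac{4\bhm\,(2j+2)!}{((2j+1)!!)^2}.
\]

\begin{prop}
\label{PropKMode}
Define $w(\sigma,r)$ by $\chi P(\sigma)^{-1}(GS_j)=wS_j$. Then $\cF^{-1}w$ has index sets $\cE_1(j+3)$ at $I^+$ and $\cE_2(2j+3)$ at $\cK^+$. Its terms of order $j+3$ at $I^+$ and of order $2j+3$ at $\cK^+$ are those of $\kappa_j\Lambda_j(G)R_j\Phi_j$.
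\end{prop}

\begin{proof}
We may assume that $G$ is supported in small $|\sigma|$. Let $F=GS_j/s_{jj}$, so that $u_F=wS_j/s_{jj}$ and $w=\la u_F,Y_j\ra$. The factor $S_j/s_{jj}=Y_j+\cO(\sigma^2)$ has no logarithms. So the leading coefficients of $u_F$ and of $\sfZ^ku_F$ have angular dependence $Y_j$.

\pfstep{Index sets.} By Lemma~\ref{LemmaLTrans}\eqref{ItLOuter}, the leading term of $u_F$ at $\tface$ is $\sigma^\beta H_jY_j$ times a polynomial in $\log|\sigma|$. It contains $\sigma^{\beta-j-1}r^{-j-1}$, and no negative powers of $\sigma$ occur at $\zface$, so $\beta\geq j+1$. Corollary~\ref{CorLI} gives the index set at $I^+$.

By Proposition~\ref{PropLRes}, $\sfZ^kU$ has order $\geq j+2k$. For $k\geq1$, let $\sigma^\gamma$ be the lowest power in this inner solution. By Lemma~\ref{LemmaKStatic}\eqref{ItKStatic2}, its coefficients are multiples of $R_jY_j$, which contribute to row $\gamma-j$. Hence $\gamma\geq2j+2k$. With~\eqref{EqELog}, this gives the index set at $\cK^+$.

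\pfstep{The leading term at $\cK^+$.} Row $j+1$ of $\tilde U$ is $(CK_j+C'J_j)Y_j$. Here $C,C'$ are constants, since $\sfZ U$ has order $\geq j+2$. As $C$ is the coefficient of $r^{-j-1}$ in $w(0,r)$, Lemma~\ref{LemmaKStatic}\eqref{ItKStatic3} gives $C=\Lambda_j(G)/(2j+1)$. By facts (a)--(c) of \S\ref{SsLR}, the only term of row $j+2$ which involves $\log r$ is $C\nu J_jY_j\log r$. By~\eqref{EqLJlog}, the constant $\nu$ satisfies
\[
  Q_0B-\nu(2D+1)J_j=-Q_1K_j
\]
for some Laurent series $B$. Multiply by $K_j$ and take the coefficient of $y^{-1}$. The term $K_jQ_0B$ is a $y$-derivative and drops out. Writing $\mathrm{CT}$ for the constant term and using $Q_0K_j=0$, we get
\[
  (2j+1)\nu=2\bhm\,\mathrm{CT}\bigl[K_j(D^2-y^2)K_j\bigr]=2\bhm\,\mathrm{CT}\bigl[-\tfrac12D(K_j^2)+j(j+1)K_j^2-2y^2K_j^2\bigr].
\]
Now $\mathsf y_j^2=|H_j|^2-\mathsf j_j^2$, where $|H_j|^2=y^{-2}+\cdots$ is a polynomial in $y^{-1}$ and $\mathsf j_j^2=\cO(y^{2j})$. Thus $\mathrm{CT}[y^2\mathsf y_j^2]=1$, and $\mathrm{CT}[\mathsf y_j^2]=0$ for $j\geq1$. It follows that $(2j+1)\nu=-4\bhm/((2j-1)!!)^2$.

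Since $\sfT U$ has order $\geq j+3$, the series $\sfZ U$ and $\sfN U$ have the same row $j+2$. Comparing the coefficients of $\sigma^{j+2}y^j$ shows that the first logarithmic term of $w$ at $\zface$ is
\[
  C\nu R_j\,\sigma^{2j+2}\log(\sigma+i0)=-\frac{4\bhm\Lambda_j(G)}{((2j+1)!!)^2}R_j\,\sigma^{2j+2}\log(\sigma+i0).
\]
By~\eqref{EqELog}, its inverse Fourier transform is $\kappa_j\Lambda_j(G)R_jt_*^{-2j-3}$, as claimed.

\pfstep{The leading term at $I^+$.} Write this term as $t_*^{-j-3}\Psi(s)$ with $s=r/t_*$. The function $P\phi_F$ vanishes to infinite order at $I^+$, so by~\eqref{EqAP} the function $t_*^{-j-3}\Psi Y_j$ is annihilated by the Minkowski operator $L+2r\pa_{t_*}(D+1)$. With $D=s\pa_s$, this says
\[
  \bigl[(D-j)(D+j+1)+2s(D+j+3)(D+1)\bigr]\Psi=0.
\]
This equation is nonsingular on $s>0$ and has indicial roots $j$ and $-j-1$ at $s=0$. Compatibility with the expansion at $\cK^+$ gives $\Psi=\kappa_j\Lambda_j(G)s^j+\cO(s^{j+1})$, which determines $\Psi$. On the other hand, with $\mathfrak t=t_*+r$,
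\[
  r^j\Phi_jY_j=-\frac{1}{2(j+1)}\pa_{\mathfrak t}\frac{r^jY_j}{(\mathfrak t^2-r^2)^{j+1}}
\]
solves the flat wave equation and equals $t_*^{-j-3}(s^j+\cO(s^{j+1}))Y_j$. Therefore $t_*^{-j-3}\Psi=\kappa_j\Lambda_j(G)r^j\Phi_j$.
\end{proof}

\subsection{The leading logarithms}
\label{SsKL}

\begin{prop}
\label{PropKTop}
Let $F\in\sD$, and let $\Lambda$ be the coefficient of $r^{-1}$ in the spherical mean of $P(0)^{-1}F(0)$. For $k\geq1$, the coefficient of $\sigma^{2k}\log^k(\sigma+i0)$ in $u_F$ is the constant
\[
  u_{2k,k}=4\bhm^{-1}(-\bhm^2)^k\zeta_k\Lambda.
\]
\end{prop}

\begin{proof}
Take $\sigma>0$. For $k\geq1$, the inner solution $\sfZ^ku_F$ has order $\geq2k$. So $u_{2k,k}$ lies in $\ker P(0)\cap\cA^{0-}(X)$, and it is constant by Lemma~\ref{LemmaKStatic}\eqref{ItKStatic2}. We can therefore compute it from the mode $j=m=0$.

Let $W$ be the corner series of $e^{-i\sigma h}\la u_F,S_0\ra Y_0$. It is obtained from $\tilde U$ by pairing with $S_0$ and multiplying by $Y_0e^{-i\sigma(h+r+2\bhm\log r)}$. These operations involve no logarithms, do not lower orders, and preserve each $\cW^\beta$. Since $\lambda_0=\frac23a^2\sigma^2+\cO(\sigma^4)$, equation~\eqref{EqIBox} gives
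\begin{equation}
\label{EqKRadial}
  (\Delta W')'=-\sigma^2\bigl(\Upsilon+\cO(\sigma^2)\bigr)W,\qquad \Upsilon:=\frac{(r^2+a^2)^2}{\Delta}-\frac23a^2.
\end{equation}
For $\sigma=0$, the solutions are spanned by $1$ and $R_\flat:=\int_r^\infty\Delta^{-1}dr$.

\pfstep{Reduction to a linear system.} By Proposition~\ref{PropLRes}, every $k$-th derivative of $W$ in $(\log r,\log\sigma)$ lies in $\cW^{2k+1}$, and it solves~\eqref{EqKRadial}. At fixed $r$, its lowest power $\sigma^\gamma$ multiplies a combination of $1$ and $R_\flat$. The first gives a term in row $\gamma$, and the second gives a negative power of $y$ in row $\gamma+1$. In both cases $\gamma\geq2k$. Hence $W$ is a formal power series in
\[
  \sigma,\qquad \xi=\sigma^2\log r,\qquad \tau=\sigma^2\log\sigma,
\]
whose coefficients are Laurent series in $r^{-1}$. In these variables, differentiation in $r$ becomes $\pa_r+\sigma^2r^{-1}\pa_\xi$.

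Put $W_2=-\Delta W'$ and $W_1=W-R_\flat W_2$. Then~\eqref{EqKRadial} becomes
\[
  \begin{pmatrix}W_1\\W_2\end{pmatrix}'=\sigma^2\bigl(\Upsilon+\cO(\sigma^2)\bigr)\begin{pmatrix}-R_\flat&-R_\flat^2\\1&R_\flat\end{pmatrix}\begin{pmatrix}W_1\\W_2\end{pmatrix}.
\]
The coefficient $\mathbf c=(c_1,c_2)$ of $\sigma^0$ in $(W_1,W_2)$ thus depends only on $(\xi,\tau)$. The coefficient of $\sigma^2r^{-1}$ in the equation gives $\pa_\xi\mathbf c=\Gamma\mathbf c$, where $\Gamma$ is the coefficient of $r^{-1}$ in $\Upsilon$ times the displayed matrix. This residue can be computed in the variable $\tilde r=r-\bhm$. We have
\[
  R_\flat=\tilde r^{-1}+\tfrac13(\bhm^2-a^2)\tilde r^{-3}+\cO(\tilde r^{-5}),\qquad
  \Upsilon=\tilde r^2+4\bhm\tilde r+7\bhm^2+\tfrac13a^2+8\bhm^3\tilde r^{-1}+\cO(\tilde r^{-2}).
\]
The parameter $a$ cancels, and
\[
  \Gamma=\begin{pmatrix}-\frac{22}3\bhm^2&-4\bhm\\[2pt] 8\bhm^3&\frac{22}3\bhm^2\end{pmatrix}.
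\]

\pfstep{Boundary conditions.} On $W$, the operator $\sfZ$ acts as $\sigma^2\pa_\tau$, and $\sfT$ acts as $\sigma^2(\pa_\tau-\pa_\xi)$. For $k\geq1$ we therefore have $k!\,u_{2k,k}=\pa_\tau^k(c_1+c_2R_\flat)(0,0)$. Since this is constant in $r$, and since $\mathbf c(0,0)=(0,\Lambda)$, we obtain
\[
  c_2(0,\tau)=\Lambda,\qquad c_1(0,\tau)=\sum_{k\geq1}u_{2k,k}\tau^k.
\]
On the other hand, $\sfT^kU$ has order $\geq2k+1$, so it has no term $\sigma^{2k}r^0$. This means $(\pa_\tau-\pa_\xi)^kc_1(0,0)=0$ for all $k\geq0$, that is, $c_1(-\tau,\tau)=0$.

Now $\mathbf c(0,\tau)=e^{\tau\Gamma}\mathbf c(-\tau,\tau)$ is proportional to the second column of $e^{\tau\Gamma}$. Hence $c_1(0,\tau)=\Lambda z(\tau)$, where $z=(e^{\tau\Gamma})_{12}/(e^{\tau\Gamma})_{22}$ solves
\[
  z'=-4\bhm-\tfrac{44}3\bhm^2z-8\bhm^3z^2,\qquad z(0)=0.
\]
The solution is $z(\tau)=4\bhm^{-1}\zeta(-\bhm^2\tau)$.
\end{proof}

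\begin{rmk}
The eigenvalues of $\sigma^2\Gamma$ are $\pm\frac76(2\bhm\sigma)^2$. They are the leading terms of the Floquet exponents of~\eqref{EqKRadial} at infinity, known in physics as the renormalized angular momentum \cite{MST96}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{ThmI}]
For small $t_*\geq0$, the solution has compact spatial support. Multiplying it by a cutoff in $t_*$ turns it into a forward solution with source in $\CIc(\R\times X^\circ)$, as in \cite[Corollary~3.11]{Hin22}. Theorem~\ref{ThmIG} then gives the index sets and the form of the expansions~\eqref{EqIK} and~\eqref{EqIScri}. By~\eqref{EqIHintz}, the terms of order $3$ at $I^+$ and $\cK^+$ are those of $c\,\Phi_0$. So $|\phi-c\,\Phi_0|\lesssim\rho_{\scri^+}\rho_{I^+}^4\la\log\rho_{I^+}\ra\rho_{\cK^+}^4$, which is~\eqref{EqIGlobal}.

By~\eqref{EqLITop}, the term with index $(3+k,k)$ at $I^+$ is $\frac c{k!}(2\bhm\log r)^k\pa_{t_*}^k\Phi_0$, which is nonzero if $c\neq0$. Writing $\log r=\log t_*-\log v$ and using $r\Phi_0\to\frac14t_*^{-2}$ at $\scri^+$, we obtain the formula for $\psi_{k,k}$.

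By~\eqref{EqELog} and Proposition~\ref{PropKTop}, for $k\geq1$,
\[
  \phi_{2k-2,k-1}=k\,(2k)!\,u_{2k,k}=4\bhm^{-1}k\,(2k)!\,(-\bhm^2)^k\zeta_k\Lambda.
\]
The case $k=1$ gives $c=-8\bhm\Lambda$, and the formula in~\eqref{EqIK} follows. The numbers $\zeta_k$ are positive because the equation for $\zeta$ has positive coefficients. The minimality of the index sets follows, since $\cE_d(3)$ is the smallest index set containing all pairs $(3+dk,k)$.

Finally, let $c\neq0$, $k\geq1$, and $n\geq0$. Row $2k$ of $\sfZ^kU$ is a regular element of $\ker P_\tface$, and it is free of logarithms by Proposition~\ref{PropLRes}. Its spherical mean is therefore
\[
  k!\,u_{2k,k}\,e^{-iy}\frac{\sin y}{y}=k!\,u_{2k,k}\sum_{n\geq0}\frac{(-2iy)^n}{(n+1)!}.
\]
So the spherical mean of $u_{2k+n,k}$ is asymptotic to a nonzero multiple of $r^n$. For $k'>k$, we have $u_{2k+n,k'}=\cO(r^{n-1})$, because $\sfZ^{k'}U$ has order $\geq2k+2$. By~\eqref{EqELog}, $\phi_{2k+n-2,k-1}$ is a nonzero multiple of $u_{2k+n,k}$ plus a combination of these other coefficients. Hence it does not vanish identically.
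\end{proof}

\section{The full Price law on Kerr spacetimes}
\label{SPF}

\begin{thm}
\label{ThmPF}
Let $\ell,\ell'\in\N_0$, and let $F\in\sD$ be supported in angular frequencies $\geq\ell'$.
\begin{enumerate}
\item\label{ItPFBound} The projection of $\phi_F$ to angular frequencies $\geq\ell$ has index sets
\[
  \cE_1(\max(\ell,\ell')+3)\ \text{ at }I^+,\qquad \cE_2(\ell+\ell'+3)\ \text{ at }\cK^+.
\]
\item\label{ItPFLead} Suppose $F=G(\sigma,r)Y_{\ell'm}$, and let $\ell\geq|m|$ with $\ell\equiv\ell'\bmod2$. Then the terms of $\la\phi_F,Y_{\ell m}\ra$ of order $\max(\ell,\ell')+3$ at $I^+$ and of order $\ell+\ell'+3$ at $\cK^+$ are those of
\begin{equation}
\label{EqPFLead}
  \sum_{\substack{|m|\leq j\leq\min(\ell,\ell')\\ j\equiv\ell\bmod2}}\kappa_j\,b_{j\ell}\,b_{j\ell'}\,\Lambda_j(G)\,R_j(r)\,(ia\pa_{t_*})^{\ell+\ell'-2j}\Phi_j,
\end{equation}
with $b_{j\ell}$, $R_j$, and $\Lambda_j$ defined in~\eqref{EqKb} and~\eqref{EqKR}.
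\end{enumerate}
\end{thm}

Every summand of~\eqref{EqPFLead} contributes at $\cK^+$, whereas only $j=\min(\ell,\ell')$ contributes at $I^+$. By Proposition~\ref{PropEWave}, the theorem applies to the forward solution of $\Box_g\phi=f\in\CIc(\R;\CIdot(X))$, with $F$ the Fourier transform of $\varrho^2f$. The leading term of the radiation field is then read off from the one at $I^+$, using
\begin{equation}
\label{EqPFRad}
  \lim_{r\to\infty}rR_j\Phi_j=(2t_*)^{-j-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ThmPF}]
The index sets shrink as $\ell$ increases, and $\phi_F$ is known to be polyhomogeneous. It therefore suffices to treat each coefficient $\la\phi_F,Y_{\ell m}\ra$ separately. By Lemma~\ref{LemmaKSph}\eqref{ItKSph2},
\[
  \la u_F,Y_\ell\ra-\sum_{j\leq N}s_{j\ell}\la u_F,S_j\ra\in\cA^{1-,N-\ell,N-\ell}(X^\pm_{\rm res}).
\]
By Lemma~\ref{LemmaEFT}, this error does not affect any given term of the expansions once $N$ is large. The $j$-th summand is the function $w$ of Proposition~\ref{PropKMode} for the source $s_{j\ell}\la F,S_j\ra$. By Lemma~\ref{LemmaKSph}\eqref{ItKSph1}, this source equals $\sigma^{n_j}G_j$ with $G_j$ smooth in $\sigma$, where
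\[
  n_j=|\ell-j|+\max(\ell'-j,0).
\]
Multiplication by $\sigma^{n_j}$ corresponds to $(i\pa_{t_*})^{n_j}$, which raises the orders at $I^+$ and $\cK^+$ by $n_j$. So the $j$-th summand contributes the index sets $\cE_1(n_j+j+3)$ and $\cE_2(n_j+2j+3)$. Part~\eqref{ItPFBound} follows from
\[
  n_j+j\geq\max(\ell,\ell'),\qquad n_j+2j\geq\ell+\ell'.
\]

In part~\eqref{ItPFLead}, the source is $s_{j\ell}s_{j\ell'}G$. It vanishes unless $j\equiv\ell\bmod2$, and we may now take $n_j=|\ell-j|+|\ell'-j|$. Both inequalities are then strict for $j>\min(\ell,\ell')$. For $j\leq\min(\ell,\ell')$, we have $n_j=\ell+\ell'-2j$ and $G_j(0)=b_{j\ell}b_{j\ell'}a^{n_j}G(0)$ by~\eqref{EqKb}. Proposition~\ref{PropKMode} gives~\eqref{EqPFLead}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmIM}]
The restrictions on $\ell$ and $m$ follow from the symmetries of~\eqref{EqIBox}. Let $\chi_1(t)$ be smooth, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. For $0\leq t\leq1$, the support of $\phi$ lies in a compact subset of $r>r_+$. So $\chi_1\phi$ is the restriction to $r>r_+$ of a forward solution with source in $\CIc(\R\times X^\circ)$, and this forward solution is polyhomogeneous on $M_+$.

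The Fourier transform of $(1_{t>0}-\chi_1)\phi$ in $t_*$ is smooth in $\sigma$ with values in $\CIc(X^\circ)$. Hence $\phi$ has the same expansions at $I^+$ and $\cK^+$ as $\phi_F$, where $F\in\sD$ is the Fourier transform of $P(1_{t>0}\phi)$. By~\eqref{EqIBox},
\[
  F=e^{i\sigma h-im\eta}\Bigl[\Bigl(\frac{(r^2+a^2)^2}\Delta-a^2\sin^2\theta\Bigr)(\phi_1-i\sigma\phi_0)+\frac{4i\bhm amr}{\Delta}\phi_0\Bigr]Y_{\ell'}.
\]
By~\eqref{EqKCos}, $F=\sum_nG_nY_n$, summed over $n\in\{\ell'-2,\ell',\ell'+2\}$ with $n\geq|m|$, where
\begin{align*}
  e^{im\eta}G_{\ell'-2}(0)&=a^2e_{\ell'}e_{\ell'-1}\phi_1,\qquad e^{im\eta}G_{\ell'+2}(0)=a^2e_{\ell'+2}e_{\ell'+1}\phi_1,\\
  e^{im\eta}G_{\ell'}(0)&=\Bigl(\frac{(r^2+a^2)^2}\Delta-a^2(1-e_{\ell'}^2-e_{\ell'+1}^2)\Bigr)\phi_1+\frac{4i\bhm amr}{\Delta}\phi_0.
\end{align*}
The lowest frequency present is $\ell_0=\ell'$ if $\ell'\leq|m|+1$, and $\ell_0=\ell'-2$ otherwise. Thus $n_\cK=\ell+\ell_0+3$ and $n_\scri=\max(\ell,\ell_0)+2$. Applying Theorem~\ref{ThmPF} to each $G_nY_n$, we obtain the stated asymptotics, with amplitudes given by~\eqref{EqPFLead} and~\eqref{EqPFRad}.

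To see that the amplitudes are nontrivial, take $\phi_0=0$. Then $G_{\ell_0}(0)$ is $\phi_1$ times a nowhere vanishing function, so it is an arbitrary element of $\CIc((r_+,\infty))$. The functionals $\Lambda_j$ are linearly independent on this space because the polynomials $p_j$ have distinct degrees. The amplitude $C_\ell(r)$ is a nonempty sum of nonzero multiples of $R_j(r)\Lambda_j(G_{\ell_0})$. It is therefore nontrivial for $r\geq r_+$ by Lemma~\ref{LemmaKStatic}\eqref{ItKStatic1}.

If $\ell\leq\ell'-2$, then $C_\ell^{\rm rad}$ is a nonzero multiple of $\Lambda_\ell(G_{\ell_0})$. If $\ell\geq\ell'$, it is a sum of nonzero multiples of $\Lambda_n(G_n)$ over the frequencies $n\leq\ell$ that are present. This sum is the integral of $\phi_1$ against a weight. The part of the weight coming from $n=\ell'$ is unbounded as $r\searrow r_+$, since $R_{\ell'}(r_+)\neq0$, while the other parts stay bounded. So the weight does not vanish identically.
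\end{proof}

\begin{rmk}
Let $a\neq0$. For a generic source containing all angular frequencies, Theorem~\ref{ThmPF} shows that the frequency $\ell$ part of $\phi$ decays at bounded radius like $t_*^{-\ell-3}$ for even $\ell$ and like $t_*^{-\ell-4}$ for odd $\ell$. Its radiation field decays like $t_*^{-\ell-2}$. This confirms the predictions in \cite{BO99} and \cite[\S1.3.1]{AAG23a}.
\end{rmk}

\begin{rmk}
For $\ell'=m=0$ and $\ell=2$, formula~\eqref{EqPFLead} gives the term $-\frac1{18}a^2c\,(3\cos^2\theta-1)\pa_{t_*}^2\Phi_0$ of $\phi$. Its radiation field agrees with \cite[Theorem~1.1]{AAG23a}. At bounded radius, our constant is $-4$ times the one displayed in the February 2021 arXiv version of that theorem. Our value can be checked directly against the equation: projecting~\eqref{EqIBox} to frequency $2$ shows that an $r$-independent coefficient $Y(\theta)$ of $t_*^{-5}$ must satisfy $6Y=12a^2c\,(\sin^2\theta-\frac23)$.
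\end{rmk}

\end{document}
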